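\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ztwo}{\mathbb{F}}
\newcommand{\spin}{\mathfrak{s}}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\BN}{\widetilde{\mathrm{BN}}}
\newcommand{\HMItil}{\widetilde{\mathit{HMI}}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\sign}{\mathrm{sign}}

\begin{document}
\title{Bar-Natan homology and the surgery exact triangle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Bar-Natan's deformation of Khovanov homology is a formal consequence of the surgery exact triangle. Consider any functor from the cobordism category of three-manifolds to abelian groups for which the triangle is exact. The operators $u$ and $v$ given by connected sum with $S^2\times S^2$ and $S^1\times S^3$ satisfy $uv=2$, and the cube of resolutions of a branched double cover is the reduced Bar-Natan cube with parameter $u$. After inverting $u$ the functor only counts spin structures, so that any finer information is $2$-primary. We also prove that ribbon homology cobordisms induce split injections in every such theory.
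\end{abstract}

\maketitle

Ozsv\'ath and Szab\'o \cite{OS} found that the surgery exact triangle, applied at all the crossings of a diagram at once, relates the Khovanov homology of a link to the Floer homology of its branched double cover. Their construction has been repeated for monopoles \cite{Blo} and instantons \cite{Sca}. When Lin \cite{Lin} carried it out for involutive monopole Floer homology, the starting page changed: it became a truncation of Bar-Natan's deformation \cite{BN} in characteristic two. The same happens in involutive Heegaard Floer homology \cite{ATZ}. In each case the page is identified by a calculation inside the theory at hand.

We prove here that the outcome of these calculations is forced by the triangle, and that the triangle also singles out the prime two. The argument uses no gradings, no K\"unneth formula and no moduli spaces. The objects involved are the following, where $\ztwo$ denotes the field with two elements.
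\begin{itemize}
\item The category $\Cob$ has as objects the closed, connected, oriented three-manifolds with an embedded ball. Its morphisms are the connected, oriented, smooth cobordisms with an embedded tube $[0,1]\times B^3$ joining the balls, up to diffeomorphism.
\item A functor $\F$ from $\Cob$ to abelian groups is \emph{exact} if $\ker\F(W_2)=\operatorname{im}\F(W_1)$ whenever $W_1$ is the $2$-handle attachment along a framed knot and $W_2$ is the subsequent $2$-handle attachment along a $(-1)$-framed meridian of that knot. This is the surgery exact triangle.
\item A closed, connected, oriented four-manifold $X$ acts on each group $\F(Y)$ through the cobordism $([0,1]\times Y)\# X$. We write $u$, $v$ and $\kappa$ for the actions of $S^2\times S^2$, $S^1\times S^3$ and the $K3$ surface.
\item For a based link $L$ and a $\Z[u]$-module $M$, we write $\BN(L;M)$ for reduced Bar-Natan homology with coefficients in $M$.
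\end{itemize}
We denote by $\Sigma(L)$ the branched double cover of $L$, and by $\bar L$ the mirror image.

\begin{thm}\label{main}
Let $\F$ be an exact functor. Then $uv=2$. Furthermore, let $D$ be a based link diagram with resolutions $D_I$. The cube formed by the groups $\F(\Sigma(D_I))$ and the $2$-handle maps between them is isomorphic, as a cube of $\Z[u]$-modules, to the reduced Bar-Natan cube of $D$ tensored with $\F(S^3)$.

In particular, if $\F$ has a link surgery spectral sequence, then the one converging to $\F(\Sigma(L))$ has $E^2$-page $\BN(\bar L;\F(S^3))$.
\end{thm}

By a link surgery spectral sequence we mean, as in \cite{OS,Blo,Lin}, one whose $E^1$-page is the total complex of the cube of $2$-handle maps. The Bar-Natan cube is built from the algebra $\Z[u][X]/(X^2-uX)$ with the coproduct
\begin{equation}\label{BNcoproduct}
\Delta_0(1)=1\otimes X+X\otimes 1-u\,1\otimes 1,\qquad \Delta_0(X)=X\otimes X,
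\end{equation}
and the reduced version is obtained by setting $X=0$ on the based circle.

When $u$ is inverted, Bar-Natan homology has one generator for each orientation of the link \cite{Lee,Turn}. Orientations up to overall reversal correspond to spin structures on $\Sigma(L)$, as recalled in \cite[Section 3]{Lin}. Our second result shows that this degeneration takes place for all three-manifolds and all cobordisms.

\begin{thm}\label{local}
Let $\F$ be an exact functor. Then $\kappa$ is invertible on $\F[u^{-1}]$, and there are isomorphisms
\[
\F(Y)[u^{-1}]\cong\bigoplus_{\spin\in\mathrm{Spin}(Y)}\F(S^3)[u^{-1}]
\]
with the following property. The component of $\F(W)$ from $\spin_0$ to $\spin_1$ is the number of spin structures on $W$ restricting to $\spin_0$ and $\spin_1$, multiplied by a monomial $u^e\kappa^m$. For given ends and spin structures on them, $e$ and $m$ depend only on the Euler characteristic and the signature of $W$.
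\end{thm}

Since $u$ divides $2$, the same description applies to $\F[1/2]$. Away from the prime two, then, no exact functor detects exotic smooth structures. Also, an exact functor with $\F(S^3)=\Z$ has rank one on the lens space $L(3,1)$. The integral Floer theories related to odd Khovanov homology \cite{Sca,QY} have rank three there. There is no conflict, because their cobordism maps depend on auxiliary orientation data. Theorem \ref{local} shows that no choice of signs can remove this dependence while keeping the triangle exact.

The third result holds before any localization. Recall that a cobordism is \emph{ribbon} if it can be built from $1$- and $2$-handles.

\begin{thm}\label{ribbon}
Let $\F$ be an exact functor, let $W:Y_0\to Y_1$ be a ribbon $\ztwo$-homology cobordism, and let $\overline W:Y_1\to Y_0$ be its mirror image. Then $\F(\overline W)\F(W)$ is the identity. In particular $\F(Y_0)$ is a summand of $\F(Y_1)$. Likewise, the double of any contractible four-dimensional $2$-handlebody acts as the identity.
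\end{thm}

Thus the homotopy four-spheres associated to balanced presentations of the trivial group are invisible to every exact functor.

\begin{example}
The functor $\HMItil$ of \cite{Lin} is exact, with $\HMItil(S^3)=\ztwo[Q]/Q^2$ and $u=Q$. For it, Theorem \ref{main} gives back Lin's description of the $E^2$-page. For the trefoil and a general module $M=\F(S^3)$, the page is $M\oplus M/uM\oplus\ker(u|_M)$. It has dimension three when $M=\ztwo$ and $u=0$, dimension four in the involutive case, and it is $M$ when $u$ is invertible.
\end{example}

\begin{example}
Let $\F(Y)$ be the free $\Z[t^{\pm1}]$-module on $\mathrm{Spin}(Y)$. Let $\F(W)$ send $\spin$ to $t^{\chi(W)}$ times the sum of the outgoing restrictions of all the extensions of $\spin$ over $W$. A spin structure on a knot exterior extends over exactly two of the three fillings in a surgery triple, so this functor is exact. Here $u=t^2$ and $v=2t^{-2}$. Hence $uv=2$ is the only relation between $u$ and $v$ that holds in general.
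\end{example}

All three theorems come from one formula for surgery on circles in a cobordism. A framed circle determines a loop $g$ in the frame bundle. Writing $X_g$ for surgery on it, we will see that
\[
X_g^2=uX_g,\qquad X_{gh}=X_g+X_h-vX_gX_h.
\]
Together with $uv=2$, these are the equations of a group scheme of order two in the classification of Tate and Oort \cite{TO}. Khovanov homology modulo two corresponds to the group scheme $\alpha_2$, and Lee's degeneration to the constant group $\Z/2$. A special case of the formula says that the two surgeries on a circle add up to $u$. This generalizes the observation in \cite{Lin} that the Gluck twist of $S^1\times S^2$ acts on involutive Floer homology by $\gamma\mapsto\gamma+Q$.

We mention the closest earlier work. Baldwin, Hedden and Lobb \cite{BHL} and Saltz \cite{Sal} axiomatize spectral sequences of link invariants, but there the relation with Khovanov homology, or a Frobenius algebra on the unknot, is part of the hypotheses. Reutter \cite{Reu} proves that semisimple field theories see only the stable diffeomorphism type, by studying the action of $S^2\times S^2$. Theorem \ref{local} is in the same spirit, with exactness in place of semisimplicity. Theorem \ref{ribbon} was proved for several specific Floer theories by Daemi, Lidman, Vela-Vick and Wong \cite{DLVW}, and we use their description of the double by surgery on circles. In Section \ref{cube} we use the universal construction of \cite{BHMV} and the twisting of Frobenius algebras from \cite{Kho}.

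\begin{remark}
We do not construct a new Floer theory, and we do not deduce the existence of the link surgery spectral sequence from exactness. In particular we do not prove the $\mathrm{Pin}(2)$ conjecture of \cite{Lin}, whose difficulty lies in the convergence. On the other hand, our proofs use exactness only for the $0$-framed unknot.
\end{remark}

\begin{question}
Is there an analogue of Theorem \ref{main} for functors defined on homology oriented cobordisms, with a universal deformation of odd Khovanov homology in place of $\BN$?
\end{question}

\textit{Organization of the paper.} Section \ref{circles} establishes the formula for surgery on circles and the relation $uv=2$. Theorems \ref{local} and \ref{ribbon} are deduced in Section \ref{spin}. Section \ref{cube} identifies the cube of resolutions and completes the proof of Theorem \ref{main}.

\vspace{0.5cm}
\section{Surgery on circles}\label{circles}

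We fix an exact functor $\F$. All handles, surgeries and connected sums are taken away from the distinguished balls and tubes, which we omit from the notation. The complement of the tube in a cobordism is connected, so a connected summand can be moved from one end to the other. Hence the action of a closed four-manifold commutes with all cobordism maps, and $\F$ takes values in $\Z[u,v]$-modules.

\vspace{0.3cm}
\textbf{The triangle of the unknot.} Let $Y^+=Y\#(S^1\times S^2)$. A four-manifold $Z$ with boundary $S^1\times S^2$ defines a cobordism from $Y$ to $Y^+$, by boundary connected sum with $[0,1]\times Y$. In the same way, a four-manifold $Z'$ with the opposite boundary defines a cobordism from $Y^+$ to $Y$. Their composite is $([0,1]\times Y)\#(Z\cup Z')$.

Let $\varphi$ be the Gluck twist of $S^1\times S^2$, which rotates the spheres by an essential loop in $SO(3)$. We take it to be the identity near the ball used for the connected sum. It extends over $S^1\times B^3$, and its square is isotopic to the identity. Define
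\begin{itemize}
\item $\iota,\alpha:\F(Y)\to\F(Y^+)$ using $S^1\times B^3$ and $D^2\times S^2$ respectively;
\item $\varepsilon,\beta:\F(Y^+)\to\F(Y)$ using the mirror images of these two cobordisms;
\item $\beta'=\beta\circ\varphi_*$.
\end{itemize}
Identifying the closed manifolds $Z\cup Z'$ gives
\begin{equation}\label{table}
\varepsilon\iota=v,\qquad \varepsilon\alpha=1,\qquad \beta\iota=\beta'\iota=1,\qquad \beta\alpha=u,
\end{equation}
while $\beta'\alpha$ is the action of the twisted bundle $S^2\tilde\times S^2$.

\begin{lemma}\label{unknot}
The manifold $S^2\tilde\times S^2$ acts as zero. The images of $\iota$ and $\alpha$ generate $\F(Y^+)$, and both maps
\[
(\varepsilon,\beta),\ (\varepsilon,\beta'):\F(Y^+)\to\F(Y)\oplus\F(Y)
\]
are injective.
\end{lemma}
\begin{proof}
The map $\alpha$ is induced by a $2$-handle along a $0$-framed unknot. The meridian of the unknot becomes the circle $S^1\times\{\mathrm{pt}\}$. Up to a diffeomorphism of the outgoing end, a $2$-handle along this circle induces $\beta$ for the framing $0$ and $\beta'$ for the framing $-1$. Exactness therefore says that $\ker\beta'=\operatorname{im}\alpha$. In particular $\beta'\alpha=0$.

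For $x\in\F(Y^+)$, the element $x-\iota\beta'x$ lies in $\ker\beta'$, so it equals $\alpha y$ for some $y$. Applying $\varepsilon$ determines $y$, and we find
\[
x=\iota\beta'x+\alpha(\varepsilon x-v\beta'x).
\]
So the two images generate, and $(\varepsilon,\beta')$ is injective. Finally $(\varepsilon,\beta)=(\varepsilon,\beta')\circ\varphi_*$.
\end{proof}

\vspace{0.3cm}
\textbf{Framed circles.} Let $W$ be a cobordism from $Y_0$ to $Y_1$, and let $\Pi(W)$ be the fundamental group of its oriented frame bundle. The kernel of the surjection $\Pi(W)\to\pi_1(W)$ is generated by the class $z$ of an essential loop in a fiber. This element is central and $z^2=1$. Spin structures on $W$ are the homomorphisms $\Pi(W)\to\Z/2$ which are nontrivial on $z$.

An oriented circle with a normal framing determines a conjugacy class in $\Pi(W)$, by placing its tangent vector first. By the Smale--Hirsch theorem this classifies framed immersed circles up to regular homotopy. In dimension four a generic regular homotopy of a union of circles is an isotopy, and it misses the tube. Hence for any $g_1,\dots,g_n\in\Pi(W)$ there is a well defined cobordism $W(g_1,\dots,g_n)$, obtained by surgery on disjoint framed circles representing these classes. We need three facts about it.
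\begin{enumerate}
\item Replacing $g_i$ by $g_i^{-1}$ does not change the result, as it amounts to reversing the tangent vector and one normal vector.
\item We have $W(z)=W\#(S^2\times S^2)$ and $W(1)=W\#(S^2\tilde\times S^2)$. Indeed, frame the boundary of a small disk by its radial vector and a normal framing of the disk. Surgery on it adds a summand $S^2\times S^2$, and the associated frame makes one full rotation, so it represents $z$. The other framing represents $1$ and adds the twisted bundle \cite[Section 5.2]{GS}.
\item We have $\Pi(W(g))=\Pi(W)/\langle\!\langle gz\rangle\!\rangle$, and $W(g,h_1,\dots,h_n)$ is obtained from $W(g)$ by surgery on the images of the $h_i$. Indeed, deleting a circle does not change $\Pi$. After the surgery, a parallel copy of the circle bounds the disk $D^2\times\{\mathrm{pt}\}$ and is framed as in (2).
\end{enumerate}
Introduce a commuting variable $X_g$ for each $g\in\Pi(W)$, and define a $\Z[u,v]$-linear map
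\[
\ev_W:\Z[u,v][X_g: g\in\Pi(W)]\to\operatorname{Hom}(\F(Y_0),\F(Y_1)),\qquad X_{g_1}\cdots X_{g_n}\mapsto\F(W(g_1,\dots,g_n)).
\]
We write $P\equiv P'$ if $\ev_W$ vanishes on the ideal generated by $P-P'$. The three facts and Lemma \ref{unknot} give
\begin{equation}\label{easy}
X_{g^{-1}}\equiv X_g,\qquad X_1\equiv0,\qquad X_z\equiv u,\qquad X_gX_h\equiv X_gX_{hgz},\qquad X_g^2\equiv uX_g.
\end{equation}

\begin{prop}\label{law}
For all $g,h\in\Pi(W)$ we have $X_{gh}\equiv X_g+X_h-vX_gX_h$.
\end{prop}
\begin{proof}
Put $R=X_{gh}-X_g-X_h+vX_gX_h$. By fact (3), multiplying $R$ by a monomial only replaces $W$ by another cobordism and $g,h$ by their images. So it suffices to prove that $\ev_W(R)=0$ for every $W$, $g$ and $h$.

Choose an embedded wedge of two circles representing the images of $g$ and $h$ in $\pi_1(W)$. Its regular neighborhood $N$ is a boundary connected sum of two copies of $S^1\times B^3$. The classes $g$ and $h$ come from elements of $\Pi(N)$ lifting the two free generators of $\pi_1(N)$, and we give these the same names. Joining $N$ to the incoming end along an arc, we write $W$ as a composite whose first factor is
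\[
V=([0,1]\times Y_0)\,\natural\, N:\ Y_0\to (Y_0^+)^+ .
\]
All the surgeries appearing in $R$ can be made in $N$, so it is enough to prove that $\ev_V(R)=0$.

Consider the mirror image $\overline V$, together with the three cobordisms obtained from it by surgery on one or both of the cores of its two copies of $S^1\times B^3$. Surgery on such a core turns $\varepsilon$ into $\beta$ or $\beta'$. By Lemma \ref{unknot}, applied twice, the four induced maps are jointly injective, whichever framings we fix on the two cores. In
\[
U=\overline V\circ V=([0,1]\times Y_0)\#(S^1\times S^3)\#(S^1\times S^3)
\]
the cores are homotopic to the two free generators, and we frame them so that they represent $gz$ and $hz$. It remains to show that $\ev_U$ vanishes on $R$, $X_{gz}R$, $X_{hz}R$ and $X_{gz}X_{hz}R$.

Surgery on $S^1\times\{\mathrm{pt}\}\subset S^1\times S^3$ gives $S^4$ for either framing. So surgery on $g$ or on $h$ removes one summand from $U$, and surgery on both removes both. After sliding one $1$-handle of $N$ over the other, we see that surgery on $gh$ also removes one summand. Hence
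\[
\ev_U(R)=v-v-v+v=0.
\]
In $U(gz)$ the class $g$ becomes trivial, so $R$ becomes $X_h-X_1-X_h+vX_1X_h\equiv0$. The same holds in $U(hz)$ by symmetry. This settles the other three cases.
\end{proof}

\begin{prop}\label{homology}
On every group $\F(Y)$ we have $uv=2$. For every cobordism $W$ and every $g\in\Pi(W)$,
\begin{equation}\label{framings}
X_g+X_{gz}\equiv u.
\end{equation}
Moreover $X_g\equiv X_h$ whenever $g$ and $h$ have the same image in $H_1(\Pi(W);\ztwo)$.
\end{prop}
\begin{proof}
Take $h=g^{-1}$ in Proposition \ref{law}. Using (\ref{easy}), we obtain
\[
0\equiv X_1\equiv 2X_g-vX_g^2\equiv(2-uv)X_g .
\]
Now let $W=([0,1]\times Y)\#(S^1\times S^3)$, and let $g$ be a lift of the circle $S^1\times\{\mathrm{pt}\}$. Then $\ev_W(X_g)$ is the identity, so $uv=2$. Taking $h=z$ in Proposition \ref{law} then gives $X_{gz}\equiv X_g+u-2X_g$, which is (\ref{framings}).

On any commutative $\Z[u,v]$-algebra, the operation $a*b=a+b-vab$ is commutative and associative, with unit $0$. By Proposition \ref{law}, the assignment $g\mapsto X_g$ is a homomorphism for this operation modulo $\equiv$, and $X_g*X_g\equiv0$. So it factors through the mod two abelianization of $\Pi(W)$.
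\end{proof}

From now on, $\F$ takes values in modules over the ring
\[
\Lambda=\Z[u,v]/(uv-2).
\]
The matrix $\left(\begin{smallmatrix}v&1\\1&u\end{smallmatrix}\right)$ formed by the compositions (\ref{table}) has determinant one over $\Lambda$. Combined with Lemma \ref{unknot}, this shows that both maps in
\begin{equation}\label{deloop}
\F(Y)\oplus\F(Y)\xrightarrow{\ \iota+\alpha\ }\F(Y^+)\xrightarrow{\ (\varepsilon,\beta)\ }\F(Y)\oplus\F(Y)
\end{equation}
are isomorphisms.

\vspace{0.5cm}
\section{Spin structures and ribbon cobordisms}\label{spin}

\textbf{Inverting $u$.} We write $\F'=\F[u^{-1}]$. We will use the following case of the stable classification of four-manifolds \cite[Theorem 2]{Kre}. Let $V$ and $V'$ be compact, simply connected, spin four-manifolds with the same connected boundary. If they induce the same spin structure on it and have the same signature, then they become diffeomorphic relative to the boundary after taking connected sums with suitable numbers of copies of $S^2\times S^2$. We apply this to cobordisms with their tubes removed.

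\begin{lemma}\label{sc}
The operator $\kappa$ is invertible on $\F'$. Let $V$ be a simply connected cobordism.
\begin{enumerate}
\item If $V$ is not spin, then $u\F(V)=0$.
\item Suppose $V$ is spin, and let $V'$ be another simply connected spin cobordism with the same ends, inducing the same spin structures on them. Then $\F'(V)=u^e\kappa^m\F'(V')$, where
\[
16m=\sign(V')-\sign(V),\qquad 2e=\chi(V)-\chi(V')-22m.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The manifold $K3\#\overline{K3}$ is stably diffeomorphic to the connected sum of $22$ copies of $S^2\times S^2$. So $\kappa$ divides a power of $u$, and it is invertible on $\F'$.

In the first case $z=1$ in $\Pi(V)$, so $u\equiv X_z= X_1\equiv0$. In the second case $m$ is an integer by Rokhlin's theorem. Exchanging $V$ and $V'$ if necessary, we may assume $m\geq0$. Then $V$ and $V'\#mK3$ have the same signature, so
\[
V\# a(S^2\times S^2)\cong V'\#mK3\#b(S^2\times S^2)
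\]
for some $a$ and $b$. Comparing Euler characteristics gives $b-a=e$.
\end{proof}

\begin{lemma}\label{sum}
For every cobordism $W$ there is an integer $n\geq0$ such that
\[
\F'(W)=u^{-n}\sum_{\mathfrak t\in\mathrm{Spin}(W)}\F'(W_{\mathfrak t}).
\]
Here $W_{\mathfrak t}$ is a simply connected spin cobordism inducing the same spin structures on the ends as $\mathfrak t$, with $\sign(W_{\mathfrak t})=\sign(W)$ and $\chi(W_{\mathfrak t})=\chi(W)+2n$.
\end{lemma}
\begin{proof}
Choose $g_1,\dots,g_n\in\Pi(W)$ whose images generate $\pi_1(W)$. By (\ref{framings}),
\[
u^n\F(W)=\ev_W\Big(\prod_{i=1}^n(X_{g_i}+X_{g_iz})\Big)=\sum_{f\in\{0,1\}^n}\F\big(W(g_1z^{f_1},\dots,g_nz^{f_n})\big).
\]
Each cobordism on the right is simply connected, and has the stated signature and Euler characteristic. By fact (3), its spin structures correspond to the spin structures of $W$ which are nontrivial on every $g_iz^{f_i}$. A given $\mathfrak t$ satisfies this condition for exactly one $f$. A given $f$ allows at most one $\mathfrak t$, because $z$ and the $g_i$ generate $\Pi(W)$. The remaining terms are not spin, and they vanish in $\F'$ by Lemma \ref{sc}.
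\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Every spin three-manifold is a spin boundary. So for each $(Y,\spin)$ we can choose a simply connected spin cobordism $Z_\spin:S^3\to Y$ inducing $\spin$. Consider
\[
\Theta_Y=\sum_\spin\F'(Z_\spin):\ \bigoplus_{\spin\in\mathrm{Spin}(Y)}\F'(S^3)\to\F'(Y).
\]
The composite $\overline Z_{\spin'}\circ Z_\spin$ is simply connected, and it is spin exactly when $\spin=\spin'$. By Lemma \ref{sc} it induces zero if $\spin\neq\spin'$, and a power of $u$ otherwise. Hence $\Theta_Y$ is injective.

Next apply Lemma \ref{sum} to $W=[0,1]\times Y$. By Lemma \ref{sc}, the term indexed by $\spin$ is a unit times $\F'(Z_\spin\circ\overline Z_\spin)$. So the identity of $\F'(Y)$ factors through $\Theta_Y$, which is therefore surjective.

Finally, let $W:Y_0\to Y_1$ be arbitrary, and apply Lemma \ref{sum} to $W\circ Z_{\spin_0}$. As $Y_0$ is connected, spin structures on this composite correspond to spin structures on $W$ extending $\spin_0$. By Lemma \ref{sc}, each of those restricting to $\spin_1$ on $Y_1$ contributes $u^e\kappa^m\F'(Z_{\spin_1})$, where
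\[
16m=\sign(Z_{\spin_1})-\sign(Z_{\spin_0})-\sign(W),\qquad 2e=\chi(W)+\chi(Z_{\spin_0})-\chi(Z_{\spin_1})-22m.
\]
This is the required formula.
\end{proof}

\vspace{0.3cm}
\textbf{Doubles.} Suppose $W:Y_0\to Y_1$ is built from $k$ $1$-handles and $n$ $2$-handles. Then $W\times[0,1]$ is a five-dimensional cobordism, relative to the boundary, from $[0,1]\times Y_0$ to $\overline W\circ W$, and it has handles of the same indices. Hence, as in \cite{DLVW},
\begin{equation}\label{double}
\overline W\circ W=V(r_1,\dots,r_n),\qquad V=([0,1]\times Y_0)\#k(S^1\times S^3),
\end{equation}
where the $r_i$ lift the classes of the attaching circles of the $2$-handles.

\begin{proof}[Proof of Theorem \ref{ribbon}]
Let $x_1,\dots,x_k\in\Pi(V)$ lift the generators of the new summands in (\ref{double}). Then
\[
H_1(\Pi(V);\ztwo)=H_1(\Pi([0,1]\times Y_0);\ztwo)\oplus\ztwo\langle x_1,\dots,x_k\rangle .
\]
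The components of the $r_i$ in the second summand form the matrix of the boundary map in the handle chain complex of $(W,Y_0)$. As $W$ is an $\ztwo$-homology cobordism, we have $k=n$ and this matrix is invertible.

By the fourth relation in (\ref{easy}), replacing $r_j$ by $r_jr_iz$ for $i\neq j$ does not change $\ev_V(X_{r_1}\cdots X_{r_n})$. Using these row operations and Proposition \ref{homology}, we may assume that $r_i=x_iy_i$ with $y_i\in\Pi([0,1]\times Y_0)$.

The $i$th summand $S^1\times S^3$ is the result of surgery on a pair of points of $[0,1]\times Y_0$. Dragging one point of each pair around a suitable loop gives a diffeomorphism of $V$, fixed on the boundary and on the tube, which takes the circle underlying $x_iy_i$ to the $i$th copy of $S^1\times\{\mathrm{pt}\}$. Surgery on these circles gives back $[0,1]\times Y_0$, whatever the framings. So $\F(\overline W\circ W)$ is the identity.

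For the last assertion, let $C$ be a contractible $2$-handlebody and take $W=([0,1]\times Y)\,\natural\,C$. Then $\overline W\circ W$ is the connected sum of $[0,1]\times Y$ with the double of $C$.
\end{proof}

The same description of doubles controls what is lost in Theorem \ref{local}.

\begin{prop}
Let $Y$ be an $\ztwo$-homology sphere obtained by surgery on an evenly framed link of $n$ components in $S^3$. Then multiplication by $u^n$ on $\F(Y)$ factors through $\F(S^3)$. In particular, if $u$ is injective on $\F(S^3)$, then $u^n$ annihilates the kernel of $\F(Y)\to\F(Y)[u^{-1}]$.
\end{prop}
\begin{proof}
Let $W:Y\to S^3$ be the mirror image of the trace of the surgery. It is spin and consists of $n$ $2$-handles, so (\ref{double}) holds with $k=0$. The group $H_1(\Pi(V);\ztwo)$ has order two and is generated by $z$. Since the double is spin, fact (3) shows that every $r_i$ is homologous to $z$. By Proposition \ref{homology}, $\F(\overline W)\F(W)=\ev_V(X_z^n)=u^n$.
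\end{proof}

\vspace{0.5cm}
\section{The cube of resolutions}\label{cube}

We first compute $\F$ on the branched double covers of all planar cobordisms. The answer is a Frobenius algebra which differs from Bar-Natan's by a unit, and we then remove this unit from the cube.

\vspace{0.3cm}
\textbf{Planar cobordisms.} Cutting a resolution open at its basepoint gives one arc and some circles in the disk $D^2$. Let $\mathcal P$ be the category whose objects are such configurations, with the endpoints of the arc fixed. Its morphisms are the surfaces in $D^2\times[0,1]$ with vertical boundary over the two endpoints, up to isotopy. We denote by $o$ the object consisting of a straight arc alone.

Thicken $D^2$ to $D^2\times[-1,1]$ and take branched double covers. The boundary of the cover of an object is the double cover of $S^2$ branched at two fixed points, and we fill it with the distinguished ball. This defines a functor $\Sigma:\mathcal P\to\Cob$. It sends the saddle at a crossing to the corresponding $2$-handle attachment in the surgery cube \cite{OS}. Let $M=\F(\Sigma(o))=\F(S^3)$.

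\begin{lemma}\label{closed}
Let $S:o\to o$ be a planar cobordism with $c$ closed components, and let $g$ be the sum of the genera of all its components. Then $\F(\Sigma(S))=u^gv^c$.
\end{lemma}
\begin{proof}
Cap $S$ with a standard disk, obtaining a closed surface with $c+1$ components in $S^3\subset S^4$. The map $\F(\Sigma(S))$ is the action of the double cover of $S^4$ branched along this surface. Pushing the components to different levels of a collar of $S^3$ shows that the surface is their split union. Each component lies in an equatorial three-sphere, and so it is unknotted in $S^4$ \cite{HK}. The double cover branched along an unknotted surface of genus $h$ is the connected sum of $h$ copies of $S^2\times S^2$. A splitting sphere has two lifts, so the cover branched along a split union of two surfaces is the connected sum of the two covers and of one copy of $S^1\times S^3$. The formula follows.
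\end{proof}

Now let $A=\Lambda[X]/(X^2-uX)$, with the counit $\epsilon(1)=v$, $\epsilon(X)=1$. In the basis $1,X$ the pairing $\epsilon(ab)$ has matrix $\left(\begin{smallmatrix}v&1\\1&u\end{smallmatrix}\right)$, so $A$ is a commutative Frobenius algebra. Inverting the matrix gives the coproduct
\begin{equation}\label{coproduct}
\Delta(1)=u\,1\otimes1-1\otimes X-X\otimes1+v\,X\otimes X,\qquad\Delta(X)=X\otimes X.
\end{equation}
The operator of adding a handle is multiplication by $u-2X+vX^2=u$. Hence a closed surface of genus $h$ evaluates to $u^hv$.

Close up the arc of each object of $\mathcal P$, apply the two-dimensional field theory of $A$, and set $X=0$ on the based circle. This defines a functor $\G$ from $\mathcal P$ to free $\Lambda$-modules, with $\G(o)=\Lambda$. By the computation just made, $\G(S)=u^gv^c$ for every $S$ as in Lemma \ref{closed}.

\begin{prop}\label{tqft}
The functors $\F\circ\Sigma$ and $\G\otimes_\Lambda M$ on $\mathcal P$ are naturally isomorphic.
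\end{prop}
\begin{proof}
Let $C$ be an object with at least one circle. Choose an innermost circle $O$, and let $C'=C\setminus O$. Choose also a path from $O$ to $C'$ whose interior misses $C$. There are two cobordisms from $C'$ to $C$: the birth of $O$, and the saddle which splits $O$ off along the path. Their mirror images are a death and a merge.

All four take place in a disk which meets $C'$ in a single arc, and the branched cover of the thickening of this disk is a ball in $\Sigma(C')$. Over it, the cover of the birth is the double cover of $B^4$ along two standard disks, namely $S^1\times B^3$. The cover of the splitting is the double cover along a standard untwisted annulus, namely $D^2\times S^2$. Identify $\Sigma(C)$ with $\Sigma(C')^+$ so that the splitting induces $\alpha$. Every diffeomorphism of $S^1\times S^2$ extends over $S^1\times B^3$, so the birth induces $\iota$. The death and the merge then induce $\varepsilon$ and $\beta$. By (\ref{deloop}), for $\mathcal H=\F\circ\Sigma$ both maps in
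\[
\mathcal H(C')^{\oplus2}\xrightarrow{\ \text{birth}+\text{split}\ }\mathcal H(C)\xrightarrow{\ (\text{death},\,\text{merge})\ }\mathcal H(C')^{\oplus2}
\]
are isomorphisms. The same holds for $\mathcal H=\G$, because the composite is the same invertible matrix and the three modules are free of equal finite rank. So it also holds for $\G\otimes M$.

By induction on the number of circles, every object $C$ admits finitely many cobordisms $S_i:o\to C$, the same for our two functors, such that
\[
\sum_i\mathcal H(S_i):\bigoplus_iM\to\mathcal H(C)\qquad\text{and}\qquad(\mathcal H(\overline S_i))_i:\mathcal H(C)\to\bigoplus_iM
\]
are isomorphisms. Use the first of these maps to identify the values of the two functors on $C$. By Lemma \ref{closed}, the functors agree on all the endomorphisms $\overline S_j\circ S_i$ of $o$. So the identification is also compatible with the second map.

Let $T:C_0\to C_1$ be any planar cobordism, and let $S_i^0$ and $S_j^1$ be the families chosen for its ends. Then $\mathcal H(T)$ is determined by the maps $\mathcal H(\overline{S^1_j}\circ T\circ S_i^0)$. These agree for the two functors, again by Lemma \ref{closed}. Hence the identifications are natural.
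\end{proof}

\vspace{0.3cm}
\textbf{Removing the twist.} Put $y=vX-1\in A$. From $uv=2$ we get $y^2=1$ and $yX=X$. Comparing (\ref{BNcoproduct}) with (\ref{coproduct}), we find
\begin{equation}\label{twist}
\Delta(a)=\Delta_0(ya)\qquad\text{for all }a\in A.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
The relation $uv=2$ is part of Proposition \ref{homology}. By Proposition \ref{tqft}, it suffices to show that the cubes of $D$ defined by $\Delta$ and by $\Delta_0$ are isomorphic over $\Lambda$, compatibly with setting $X=0$ on the based circle. We will assign an integer weight to each circle of each resolution so that along every edge of the cube:
\begin{itemize}
\item the circles not involved in the saddle keep their weights;
\item the total weight of the circles involved changes by an odd number for a splitting, and by an even number for a merge.
\end{itemize}

Give the regions of the closed diagram in the plane a checkerboard coloring, with the unbounded region white. It induces a coloring for each resolution $D_I$. Call a circle \emph{negative} if the region just inside it is white, and let $N_I$ be the number of negative circles. If $\chi_I$ is the Euler characteristic of the black part, then the number of circles in $D_I$ is $\chi_I+2N_I$.

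Changing the $i$th crossing from its $0$- to its $1$-resolution changes $\chi_I$ by a number $\delta_i=\pm1$ which depends only on $i$. If $\delta_i=-1$, then $N_I$ changes by $1$ for a splitting and by $0$ for a merge. If $\delta_i=1$, it changes by $0$ for a splitting and by $-1$ for a merge. At each crossing with $\delta_i=1$, put a mark on one of the two arcs of its $1$-resolution, once and for all. Define the weight of a circle to be the number of marks on it, plus one if it is negative. A circle not involved in a saddle keeps both its marks and its sign, so the two conditions hold.

At the vertex $I$, let $\Psi_I$ multiply the tensor factor of each circle by $y$ raised to the weight of that circle. This is an automorphism, and it descends to the reduced module. The product and both coproducts are maps of $A$-bimodules, so a factor $y$ can be moved freely among the circles involved in a saddle. Let $d$ and $d_0$ be the maps of an edge from $I$ to $J$ in the two cubes. Since $y^2=1$, the conditions on the weights and (\ref{twist}) give
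\[
\Psi_J\circ d=d_0\circ\Psi_I .
\]
So the cubes are isomorphic, and tensoring with $M$ proves the statement about the cube of $D$.

The link surgery spectral sequence converging to $\F(\Sigma(L))$ starts from the cube of a diagram of $\bar L$, see \cite{OS,Lin}. Its $E^2$-page is the homology of the total complex of that cube, which is $\BN(\bar L;\F(S^3))$.
\end{proof}

\vspace{0.5cm}
\end{document}
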